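\documentclass[12pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newenvironment{proof}{\noindent{\it Proof:} }{\hfill$\Box$\par\medskip}
\newenvironment{ex}{\medskip\noindent{\it Example:} }{\par\medskip}
\newenvironment{rem}{\medskip\noindent{\it Remark:} }{\par\medskip}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cW}{{\cal W}}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}

\begin{document}

\begin{center}
{\LARGE Unitarity and positivity in the Weyl algebra}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

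\begin{abstract}
Algebraic relations between unbounded operators need not have the consequences that they have for bounded ones. Two questions of this kind are answered for differential operators with polynomial coefficients. Every automorphism of the $n$-th complex Weyl algebra is shown to be implemented by a unitary operator on $L^2(\C^n)$ that preserves the Schwartz space, with no assumption of tameness. On the other hand, the product of two commuting positive elements of the Weyl algebra need not be positive in the Schr\"odinger representation, which solves a problem of Savchuk and Schm\"udgen.
\end{abstract}

\section{Introduction}

In classical mechanics, an automorphism of the Poisson algebra of polynomials is automatically a transformation of phase space. In quantum mechanics, an automorphism of the algebra of polynomial observables only provides new operators that obey the canonical commutation relations on a dense domain. The Stone--von Neumann theorem does not apply to such operators, since they may fail to exponentiate to the Weyl relations even if each of them is essentially self-adjoint \cite{Nelson,Fuglede}. It is therefore not clear that the automorphism acts on states. We begin with a precise form of this question and its known cases, and then state our results.

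Let $\cA_n$ be the $n$-th complex Weyl algebra, generated by the coordinates $w_1,\ldots,w_n$ of $\C^n$ and the derivatives $\partial_j=\partial/\partial w_j$. It acts on the Schwartz space $\cS(\C^n)=\cS(\R^{2n})$. All algebra homomorphisms below are unital and $\C$-linear.

\begin{defi}
An endomorphism $\phi$ of $\cA_n$ is {\em implementable} if there is a unitary operator $U$ on $L^2(\C^n)$ such that $U\cS(\C^n)=\cS(\C^n)$ and $Ua=\phi(a)U$ on $\cS(\C^n)$ for all $a\in\cA_n$.
\end{defi}

\begin{ex}
Linear automorphisms are implemented by the Weil representation of ${\rm Sp}_{2n}(\C)$ \cite{Weil}. For a polynomial $f(w)$, the automorphism $w_j\mapsto w_j$, $\partial_j\mapsto\partial_j-\partial f/\partial w_j$ is implemented by multiplication with the phase $\exp(f-\bar f)$. These two families generate the group of {\em tame} automorphisms. For $n=1$ all automorphisms are tame, by a theorem of Dixmier \cite{Dixmier}.
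\end{ex}

For $n\geq2$, Dixmier's theorem is not available and there is no formula from which to build $U$. Belov-Kanel and Kontsevich conjectured that $\Aut\cA_n$ is the group of polynomial symplectomorphisms. The expectation that the Weil representation of a local field extends to this whole group belongs to the same circle of ideas \cite{BKK,Kontsevich}. A construction by way of classical geometry is delicate: Kanel-Belov and Fedorov \cite{KF} have shown that a Lagrangian affine space need not have a quantization of the kind predicted in \cite{Kontsevich}. We work directly with the quantum algebra.

\begin{theo}\label{th:Main}
An endomorphism of $\cA_n$ is implementable if and only if it is an automorphism, and the implementing operator is unique up to a phase. The Weil representation of ${\rm Sp}_{2n}(\C)$ therefore extends to a faithful irreducible projective unitary representation of $\Aut\cA_n$ on $L^2(\C^n)$.
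\end{theo}

Surjectivity is a real restriction, because Alp\"oge's counterexample to the Jacobian conjecture gives non-surjective endomorphisms for $n\geq3$; see \cite{KF}. The theorem concerns the local field $\C$. We do not prove its analogs for $\R$ or for non-archimedean fields.

Our second result shows how much can fail for operators that merely commute. Let $\cW_d$ be the $*$-algebra of all differential operators with polynomial coefficients on $\R^d$. An element $a\in\cW_d$ is {\em positive} if $\langle u,au\rangle\geq0$ for all $u\in\cS(\R^d)$. Savchuk and Schm\"udgen \cite[Problem~3]{SS} asked whether the product of two commuting positive elements of $\cW_d$ is positive. They noted that this would make every element of their minimal non-commutative preordering positive.

\begin{theo}\label{th:Product}
For every $d\geq1$ there are commuting hermitian squares $a_\pm=k_\pm^*k_\pm$ in $\cW_d$ whose product is not positive. For $d\geq2$ there are commuting elements $b_\pm\geq1$ of $\cW_d$ whose product is not bounded below.
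\end{theo}

The proof of Theorem~\ref{th:Main} uses the fact that holomorphic differential operators commute with their adjoints, which is also basic to the work of Etingof, Frenkel and Kazhdan \cite{EFK}. Its one deep input is the Hermitian duality theorem for holonomic modules, which we recall in Section~\ref{sec:Prelim}. In Section~\ref{sec:Exp} we implement exponential automorphisms by solving a Schr\"odinger equation in complex time and showing that positivity forces unitarity. Section~\ref{sec:General} completes the proof of Theorem~\ref{th:Main} and gives the example for Theorem~\ref{th:Product}, which can be read independently.

\section{Preliminary results}\label{sec:Prelim}

\subsection{Algebras of operators}

We write $\cS=\cS(\R^d)$, with an inner product that is linear in its second argument. The algebra $\cW_d$ is generated by the positions and momenta, which we list as hermitian elements $y_1,\ldots,y_{2d}$. Total degree in the $y_j$ is denoted by $\deg$. The top-degree part $\sigma(a)$ of $a\neq0$ is a homogeneous polynomial on $\R^{2d}$, and $\sigma(ab)=\sigma(a)\sigma(b)$. Weyl algebras are simple Noetherian domains. In particular, any two non-zero elements have a non-zero common left multiple and a non-zero common right multiple.

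Let $Q^s$, with norm $\|\cdot\|_s$, be the Sobolev scale of the harmonic oscillator, so that $Q^0=L^2$, $\bigcap_sQ^s=\cS$ and $\bigcup_sQ^s=\cS'$. We use the following standard facts \cite[Chapter~IV]{Shubin}. An element $a\in\cW_d$ of degree $k$ is bounded from $Q^s$ to $Q^{s-k}$. If $\sigma(a)$ has no real zero except the origin, then $av\in Q^s$ implies $v\in Q^{s+k}$, with $\|v\|_{s+k}\leq c_{s,t}(\|av\|_s+\|v\|_t)$ for every $t$. Every continuous operator $\cS\to\cS'$ is bounded from $Q^r$ to $Q^{-r}$ for some $r$, and it has a tempered kernel and a tempered Weyl symbol.

Let $\cB$ be the $*$-algebra of continuous operators on $\cS$ whose adjoints also restrict to continuous operators on $\cS$. Implementing operators belong to $\cB$ by the closed graph theorem. The product of two subspaces of $\cB$ means the span of the products of their elements.

For $d=2n$ we abbreviate $\cA=\cA_n$ and $\cW=\cW_{2n}$. Since $w_j^*=\bar w_j$ and $\partial_j^*=-\bar\partial_j$, the algebra $\cA^*$ commutes with $\cA$, and $\cW=\cA\otimes\cA^*$. Every $\phi\in\Aut\cA$ extends to the $*$-automorphism
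\[
 \hat\phi(ab^*)=\phi(a)\phi(b)^*\,,\qquad a,b\in\cA\,,
\]
of $\cW$. If $U$ implements $\phi$, taking adjoints gives $Ub=\hat\phi(b)U$ for all $b\in\cW$.

\begin{lemma}\label{lem:Commutant}
Let $K\colon\cS\to\cS'$ be continuous. If $K$ commutes with $\cW_d$, it is a scalar. If $d=2n$ and $K$ commutes with $\cA$, then $K\in\cA^*$.
\end{lemma}
\begin{proof}
The commutator with an element of degree one acts on Weyl symbols as a constant multiple of the Poisson bracket. In the first case, all derivatives of the symbol of $K$ therefore vanish. In the second case, let $\pi_j$ be the symbol of $\partial_j$. The functions $w_j,\pi_j$ are complex linear coordinates on $\R^{4n}$, and brackets with them are non-zero multiples of $\partial/\partial\pi_j$ and $\partial/\partial w_j$. The symbol of $K$ is thus antiholomorphic and tempered, so it is a polynomial in the $\bar w_j$ and $\bar\pi_j$.
\end{proof}

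\subsection{Intertwiners}

\begin{defi}
The space $\cI(\phi)$ of {\em intertwiners} of $\phi\in\Aut\cA$ consists of all continuous $K\colon\cS\to\cS'$ such that $Ka=\phi(a)K$ for all $a\in\cA$.
\end{defi}

No condition involving $\cA^*$ is imposed, so $\cI(\phi)$ is an $\cA^*$-bimodule.

\begin{lemma}\label{lem:Regular}
$\cI(\phi)\subset\cB$. If some non-zero $K\in\cI(\phi)$ satisfies $Kb=\hat\phi(b)K$ for all $b\in\cW$, then $\phi$ is implementable.
\end{lemma}
\begin{proof}
The operator $\sum_j((w_j^k)^*w_j^k+(\partial_j^k)^*\partial_j^k)$ has the elliptic top-degree part $\sum_j(|w_j|^{2k}+|\pi_j|^{2k})$. Hence
\begin{equation}\label{Elliptic}
 \|v\|_{k-r}\leq c_{k,r}\Bigl(\|v\|_{-r}+\sum_j\|w_j^kv\|_{-r}+\sum_j\|\partial_j^kv\|_{-r}\Bigr)
\end{equation}
for every $v\in\cS'$ for which the right-hand side is finite. Let $K\in\cI(\phi)$ be bounded from $Q^r$ to $Q^{-r}$. For all $a\in\cA$ and $u\in\cS$ we have $aKu=K\phi^{-1}(a)u\in Q^{-r}$. By (\ref{Elliptic}), $K$ maps $\cS$ continuously to $\cS$. Transposition preserves $\cA$, and $a^tK^t=K^t\phi(a)^t$, so the same argument applies to the transpose $K^t$. Since $K^*u=\overline{K^t\bar u}$, we obtain $K\in\cB$.

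Under the additional assumption, $K^*K$ and $KK^*$ commute with $\cW$. They are positive scalars by Lemma~\ref{lem:Commutant}, so a multiple of $K$ is a unitary element of $\cB$.
\end{proof}

\subsection{Tempered solutions}

Let $X$ be a complex manifold, $\bar X$ its conjugate, ${\rm Db}_X$ the sheaf of distributions, and ${\cal M}$ a holonomic $\cD_X$-module. We rely on two published theorems.
\begin{enumerate}
\item {\em Hermitian duality:} ${\cal E}xt^i_{\cD_X}({\cal M},{\rm Db}_X)=0$ for $i>0$, and ${\cal H}om_{\cD_X}({\cal M},{\rm Db}_X)$ is a holonomic $\cD_{\bar X}$-module. Kashiwara \cite{Kashiwara} proved this for regular singularities. The general case is due to Sabbah and Mochizuki \cite{Mochizuki}, \cite[Chapter~12]{Sabbah}, and rests on the resolution of turning points by Mochizuki and by Kedlaya \cite{Kedlaya}.
\item {\em Global filtrations:} every holonomic module has a global good filtration (Malgrange \cite{Malgrange}). In particular, it is an increasing union of coherent ${\cal O}$-submodules.
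\end{enumerate}
We need the following global consequence. Recall that a finitely generated $\cA_m$-module is holonomic if the operators of degree at most $k$, applied to its generators, span a space of dimension $O(k^m)$.

\begin{lemma}\label{lem:Ext}
If $M$ is a holonomic $\cA_m$-module, then ${\rm Ext}^1_{\cA_m}(M,\cS'(\C^m))=0$.
\end{lemma}
\begin{proof}
Let $X={\mathbb P}^m$, and let $H$ be the hyperplane at infinity, with local equation $h$. The direct image of $M$ on $X$ has a holonomic analytification ${\cal M}={\cal M}(*H)$. Set
\[
 {\cal T}={\rm Db}_X\otimes_{{\cal O}_{\bar X}}{\cal O}_{\bar X}(*H)\,,\qquad
 {\cal N}={\cal H}om_{\cD_X}({\cal M},{\rm Db}_X)\,.
\]
A germ of a distribution supported in $H$ is annihilated by a power of $\bar h$, and every germ can be divided by $h$ and by $\bar h$. Thus ${\cal T}$ is the sheaf of distributions on the complement of $H$ that locally extend across $H$. It is a fine sheaf of $\cD_X(*H)$-modules, with global sections $\cS'(\C^m)$. Since localization is flat and ${\cal M}$ is coherent,
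\[
 {\cal E}xt^i_{\cD_X(*H)}({\cal M},{\cal T})={\cal E}xt^i_{\cD_X}({\cal M},{\cal T})
 ={\cal E}xt^i_{\cD_X}({\cal M},{\rm Db}_X)\otimes_{{\cal O}_{\bar X}}{\cal O}_{\bar X}(*H)\,.
\]
A resolution of $M$ by finitely generated free $\cA_m$-modules gives a free resolution of ${\cal M}$ over $\cD_X(*H)$. By Hermitian duality, its homomorphisms into ${\cal T}$ form a fine resolution of ${\cal N}(*H)$. Write ${\cal N}=\bigcup_k{\cal N}_k$ with ${\cal N}_k$ coherent over ${\cal O}_{\bar X}$. Taking global sections and using compactness of $X$, we find
\[
 {\rm Ext}^1_{\cA_m}(M,\cS'(\C^m))=H^1(\bar X,{\cal N}(*H))
 =\varinjlim_k\varinjlim_l H^1(\bar X,{\cal N}_k(lH))\,.
\]
The inner limit is zero by Serre's vanishing theorem.
\end{proof}

\section{Unitary implementation: Exponential case}\label{sec:Exp}

\begin{defi}
An element $P\in\cA$ is {\em locally nilpotent} if every $a\in\cA$ is annihilated by a power of $\ad P=[P,\cdot]$. The automorphisms $\alpha_\tau=\exp(\tau\ad P)$, $\tau\in\C$, are then called {\em exponential}.
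\end{defi}

We fix such a $P$. For each $a\in\cA$, the element $\alpha_\tau(a)$ is a polynomial in $\tau$.

\begin{prop}\label{prop:Exp}
Every exponential automorphism is implementable. More precisely:
\begin{enumerate}
\item For all sufficiently small $\tau$, the products $\cI(\alpha_\tau)\cI(\alpha_{-\tau})$ and $\cI(\alpha_{-\tau})\cI(\alpha_\tau)$ are non-zero.
\item If $\phi\in\Aut\cA$ and both $\cI(\phi)\cI(\phi^{-1})$ and $\cI(\phi^{-1})\cI(\phi)$ are non-zero, then $\phi$ is implementable.
\end{enumerate}
\end{prop}

The first assertion follows from the two numbered ones because $\alpha_\tau=(\alpha_{\tau/k})^k$. Property~1 is proved in Section~\ref{sec:Time}, and property~2 in Sections~\ref{sec:Positivity} and~\ref{sec:Reality}.

\subsection{Evolution in complex time}\label{sec:Time}

We adjoin $\tau$ and $\partial_\tau$ to $\cA$, obtaining $\cA_{n+1}$, and introduce the constraint $C=\partial_\tau-P$. Division with remainder gives
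\begin{equation}\label{Split}
 \cA_{n+1}=\cA[\tau]\oplus\cA_{n+1}C\,.
\end{equation}
This is the splitting into the commutant of a clock and the left ideal of a constraint used by Bojowald and Tsobanjan \cite{BT}, here with a complex clock. The constraint commutes with every $\alpha_\tau(a)\in\cA[\tau]$, since $\partial\alpha_\tau(a)/\partial\tau=[P,\alpha_\tau(a)]$.

By the kernel theorem, an element $G$ of $\cS'(\C\times\C^n\times\C^n)$ is a tempered distribution in $\tau$ whose values are operators $\cS\to\cS'$. The algebra $\cA_{n+1}$ acts on such $G$ from the left, and $\cA$ acts by composition from the right. Together they give the usual action of $\cD=\cA_{n+1}\otimes\cA^{\rm op}\cong\cA_{2n+1}$ on $\cS'(\C^{2n+1})$.

\begin{lemma}\label{lem:Green}
There is a $G\in\cS'(\C^{2n+1})$ such that $CG=\pi\delta(\tau){\bf 1}$ and
\begin{equation}\label{Heis}
 Ga=\alpha_\tau(a)G\qquad\mbox{for all }a\in\cA\,.
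\end{equation}
\end{lemma}
\begin{proof}
Make $M'=\cA_{n+1}$ into a $\cD$-module by left multiplication and the right action $m\cdot a=m\alpha_\tau(a)$. Evaluation at $1$ identifies ${\rm Hom}_{\cD}(M',\cS'(\C^{2n+1}))$ with the space of solutions of (\ref{Heis}). Right multiplication by $C$ is an injective $\cD$-linear endomorphism of $M'$, and it induces $G\mapsto CG$ on these solutions.

By (\ref{Split}), its cokernel $M$ is the cyclic module $\cA[\tau]$, on which $\partial_\tau$ acts by $m\mapsto\partial m/\partial\tau+mP$. Each generator of $\cD$ raises the total degree in $\cA[\tau]$ by a bounded amount. Thus $M$ has growth $O(k^{2n+1})$ and is holonomic. By Lemma~\ref{lem:Ext}, $C$ is surjective on the solutions of (\ref{Heis}). Finally, $\pi\delta(\tau){\bf 1}$ is such a solution because $\alpha_0={\rm id}$.
\end{proof}

\begin{lemma}\label{lem:Family}
There are operators $F(\tau)\in\cI(\alpha_\tau)$, $|\tau|<1$, uniformly bounded from $Q^s$ to $Q^{-s}$ for some $s$, such that $F(\tau)v\to v$ in $\cS$ as $\tau\to0$, for every $v\in\cS$.
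\end{lemma}
\begin{proof}
Set $F=\bar\tau G$. It satisfies (\ref{Heis}) and $\partial_\tau F=PF$. Since $F$ is tempered, there is an $r$ such that each scalar distribution $f_{u,v}=\langle u,Fv\rangle$ lies in the Sobolev space $H^{-r}$ of the disc $|\tau|<2$, with norm at most $c\|u\|_r\|v\|_r$. We have
\[
 \partial_\tau^kf_{u,v}=f_{(P^*)^ku,v}\,,
\]
and $\partial_\tau^k$ is elliptic on $\C$. Hence $f_{u,v}$ is smooth. The interior estimate for $k=r+2$ gives
\[
 \sup_{|\tau|\leq1}|f_{u,v}(\tau)|\leq c'\|u\|_s\|v\|_s
\]
for some fixed $s$. This defines weakly continuous, uniformly bounded operators $F(\tau)\colon Q^s\to Q^{-s}$. They belong to $\cI(\alpha_\tau)$ by (\ref{Heis}).

For fixed $a\in\cA$ and $v\in\cS$, the vectors $aF(\tau)v=F(\tau)\alpha_{-\tau}(a)v$ are bounded in $Q^{-s}$. By (\ref{Elliptic}), the $F(\tau)v$ form a bounded, hence relatively compact, subset of $\cS$. Therefore $\tau\mapsto F(\tau)v$ is continuous in $\cS$.

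It remains to show that $F(0)={\bf 1}$. The function $1/\bar\tau$ is locally integrable, and $\partial_\tau(1/\bar\tau)=\pi\delta$. On the unit disc, $R=G-F/\bar\tau$ therefore satisfies $\bar\tau R=0$ and
\begin{equation}\label{Remainder}
 \partial_\tau R=PR+\pi\delta(\tau)\,({\bf 1}-F(0))\,.
\end{equation}
The matrix elements of $R$ are combinations of derivatives of $\delta$, of uniformly bounded order. Suppose that $R\neq0$, and let $k$ be the largest order that occurs in any matrix element. Some matrix element on the left of (\ref{Remainder}) has order $k+1$, whereas all those on the right have order at most $k$. Hence $R=0$, and (\ref{Remainder}) gives $F(0)={\bf 1}$.
\end{proof}

By Lemma~\ref{lem:Family}, $\langle v,F(\mp\tau)F(\pm\tau)v\rangle\to\|v\|^2$ as $\tau\to0$. This proves property~1.

\subsection{Positivity and invertible bimodules}\label{sec:Positivity}

In this subsection $d$ is arbitrary. For $\zeta\in\R^{2d}$, let $V_\zeta$ be the unitary Weyl operator with $V_\zeta^*y_jV_\zeta=y_j+\zeta_j$, and write $T_\zeta=V_\zeta^*TV_\zeta$. Every $T\in\cB$ is bounded from some $Q^k$ to $L^2$, so that
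\begin{equation}\label{Growth}
 |\langle u,T_\zeta v\rangle|\leq c_{u,v}(1+|\zeta|)^k\qquad\mbox{for all }u,v\in\cS\,,
\end{equation}
with $k$ independent of $u$ and $v$. The next lemma is a form of microlocal ellipticity at infinity; compare \cite{Hormander}.

\begin{lemma}\label{lem:Decay}
Let $T\in\cB$ satisfy $tTy_j=t'T$ for some $j$ and non-zero $t,t'\in\cW_d$. If $\sigma(t')\neq\sigma(t)\sigma(y_j)$, there is a $\zeta\neq0$ such that $\langle u,T_{\rho\zeta}v\rangle$ decreases faster than every power of $\rho$ as $\rho\to\infty$, for all $u,v\in\cS$.
\end{lemma}
\begin{proof}
Let $m=\max(\deg t+1,\deg t')$. The part $\gamma$ of degree $m$ in $\sigma(t)\sigma(y_j)-\sigma(t')$ is a non-zero polynomial. Choose a real $\zeta$ with $\gamma(\zeta)\neq0$, conjugate the relation by $V_{\rho\zeta}$, and divide by $\gamma(\zeta)\rho^m$. This expresses $T_{\rho\zeta}$ as a finite sum of terms $\rho^{-l}\,b\,T_{\rho\zeta}\,b'$, with $l\geq1$ and with $b,b'\in\cW_d$ independent of $\rho$. If all matrix elements of $T_{\rho\zeta}$ are $O(\rho^k)$, they are therefore all $O(\rho^{k-1})$. The claim follows by iteration from (\ref{Growth}).
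\end{proof}

\begin{lemma}\label{lem:Rigid}
If $N,N'\subset\cB$ are $\cW_d$-bimodules with $NN'=N'N=\cW_d$, then ${\bf 1}\in N^*N$.
\end{lemma}
\begin{proof}
The bimodules $E=N^*N$ and $E'=N'N'^*$ satisfy $EE'=E'E=\cW_d$. Write ${\bf 1}=\sum_iK_i'K_i$ with $K_i\in N$ and $K_i'\in N'$, and put
\[
 T=\sum_iK_i^*K_i\in E\,,\qquad T'=\sum_iK_i'K_i'^*\,.
\]
The Cauchy--Schwarz inequality gives $\|v\|^4\leq\langle v,T'v\rangle\langle v,Tv\rangle$. Fix a unit vector $u\in\cS$ and set $h(\zeta)=\langle u,T_\zeta u\rangle$. Applying (\ref{Growth}) to $T$ and $T'$, we find $c,k>0$ with
\begin{equation}\label{Lower}
 c^{-1}(1+|\zeta|)^{-k}\leq h(\zeta)\leq c\,(1+|\zeta|)^k\,.
\end{equation}

We first introduce a degree on $E$. Let $e\in E$ and $e'\in E'$ be non-zero. Since ${\bf 1}\in EE'$, there are $f'\in E'$ and $f\in E$ with $f'e\neq0$ and $e'f\neq0$. Both products lie in the domain $\cW_d$, so $f'ee'f\neq0$. Thus
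\begin{equation}\label{Domain}
 ee'\neq0\qquad\mbox{for all non-zero }e\in E,\ e'\in E'\,.
\end{equation}
Fix a non-zero $e'\in E'$. The map $\iota\colon E\to\cW_d$, $\iota(e)=ee'$, is then injective and left $\cW_d$-linear.

We claim that
\begin{equation}\label{Degree}
 \deg\iota([y,e])\leq\deg\iota(e)
\end{equation}
for every generator $y=y_j$ and every non-zero $e\in E$. The elements $\iota(T)$ and $\iota(Ty)=T(ye')$ are non-zero by (\ref{Domain}), because $y$ is injective on $\cS$. Choose non-zero $t,t',s,s'\in\cW_d$ such that
\[
 t\,\iota(Ty)=t'\,\iota(T)\,,\qquad \iota(Ty)\,s=\iota(T)\,s'\,.
\]
The first equation gives $tTy=t'T$. By Lemma~\ref{lem:Decay} and the lower bound in (\ref{Lower}), $\sigma(t')=\sigma(t)\sigma(y)$. Taking top-degree parts in both equations, we obtain $\sigma(s')=\sigma(s)\sigma(y)$. The second equation and (\ref{Domain}) give $ye's=e's'$, so $\iota(ey)s=\iota(e)s'$ for every $e\in E$. Hence $\iota(ey)$ has the same top-degree part as $y\,\iota(e)=\iota(ye)$, which proves (\ref{Degree}).

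The space $E_0=\{e\in E:\deg\iota(e)\leq\deg\iota(T)\}$ is finite-dimensional and contains $T$. By (\ref{Degree}), it is invariant under the maps $\ad y_j$, which commute with one another. Suppose that they have no common null vector in $E_0$. Then zero is not a joint eigenvalue, so a polynomial in these maps with constant term one annihilates $T$. Differentiating $T_\zeta$ with respect to $\zeta$ amounts to applying the $\ad y_j$ to $T$, up to an invertible linear change of variables. Thus $q(\partial/\partial\zeta)h=0$ for a polynomial $q$ with $q(0)=1$.

The Fourier transform of the tempered function $h$ then vanishes near the origin. Hence $\int h|g|^2=0$ for every Schwartz function $g$ whose Fourier transform is supported sufficiently close to the origin. This contradicts $h>0$. Some non-zero element of $E_0$ therefore commutes with $\cW_d$, and it is a scalar by Lemma~\ref{lem:Commutant}.
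\end{proof}

\subsection{Reality conditions}\label{sec:Reality}

We can now prove property~2. The two products in its hypothesis commute with $\cA$. By Lemma~\ref{lem:Commutant} they are non-zero two-sided ideals of the simple algebra $\cA^*$, so both equal $\cA^*$. The spaces
\[
 N=\cA\,\cI(\phi)=\cI(\phi)\cA\,,\qquad N'=\cA\,\cI(\phi^{-1})=\cI(\phi^{-1})\cA
\]
are therefore $\cW$-bimodules in $\cB$ with $NN'=N'N=\cW$. Lemma~\ref{lem:Rigid} gives
\[
 N'^*\subset N'^*N^*N=(NN')^*N=N\,.
\]
Let $L$ be the adjoint of a non-zero element of $\cI(\phi^{-1})$. Then $L\in N$, and
\begin{equation}\label{Anti}
 La^*=\phi(a)^*L\qquad\mbox{for all }a\in\cA\,.
\end{equation}

For $z\in\{w_1,\ldots,w_n,\partial_1,\ldots,\partial_n\}$, define $D_z\colon N\to N$ by $D_zL=\phi(z)L-Lz$. These maps preserve (\ref{Anti}), because $\cA$ commutes with $\cA^*$. For $b\in\cA$ and $K\in\cI(\phi)$ we have
\[
 D_z(\phi(b)K)=\phi([z,b])K\,,
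\]
so every sufficiently long product of the $D_z$ annihilates $L$. Replace $L$ by its image under a product of maximal length that does not annihilate it. The new $L$ satisfies (\ref{Anti}) as well as $D_zL=0$ for all $z$. Hence $Lb=\hat\phi(b)L$ for all $b\in\cW$, and $\phi$ is implementable by Lemma~\ref{lem:Regular}. Proposition~\ref{prop:Exp} follows.

\section{General polynomial operators}\label{sec:General}

\subsection{Arbitrary automorphisms}

We do not need to know whether exponential automorphisms generate $\Aut\cA$. It suffices to double the variables, as in Whitehead's lemma in $K$-theory.

\begin{lemma}\label{lem:Double}
For every $\phi\in\Aut\cA_n$, the automorphism $\phi\otimes\phi^{-1}$ of $\cA_{2n}=\cA_n\otimes\cA_n$ is a product of exponential automorphisms.
\end{lemma}
\begin{proof}
The exchange $\chi$ of the two factors belongs to ${\rm Sp}_{4n}(\C)$. This group is generated by transvections, which are the exponential automorphisms $\exp(\tau\ad\ell^2)$ with $\ell$ a linear combination of the generators. Conjugates of exponential automorphisms are exponential, and
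\[
 \phi\otimes\phi^{-1}=\bigl((\phi\otimes{\rm id})\,\chi\,(\phi\otimes{\rm id})^{-1}\bigr)\,\chi\,.
\]
\end{proof}

\noindent{\it Proof of Theorem~\ref{th:Main}:}
Let $\phi$ be an automorphism. By Lemma~\ref{lem:Double} and Proposition~\ref{prop:Exp}, some unitary $V$ on $L^2(\C^n)\otimes L^2(\C^n)$ implements $\phi\otimes\phi^{-1}$. Choose $u,u'\in\cS$ such that the bounded operator $K$ defined by
\[
 \langle v,Kv'\rangle=\langle v\otimes u,V(v'\otimes u')\rangle
\]
is non-zero. It satisfies $Kb=\hat\phi(b)K$ for all $b\in\cW$, so $\phi$ is implementable by Lemma~\ref{lem:Regular}.

Conversely, let $U$ implement an endomorphism $\phi$. Then $U^*\cA^*U$ commutes with $U^*\phi(\cA)U=\cA$, so it lies in $\cA^*$ by Lemma~\ref{lem:Commutant}. Taking adjoints gives $\cA\subset U\cA U^*=\phi(\cA)$. Thus $\phi$ is surjective, and it is injective because $\cA$ is simple.

If $U$ and $U'$ implement the same automorphism, $U^*U'$ commutes with $\cW$ and is a scalar. We thus obtain a projective representation, which is faithful because $U$ determines $\phi$. It is irreducible because the translations of the $w_j$ and $\partial_j$ are implemented by the Weyl operators.\hfill$\Box$
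\medskip

The theorem also identifies the generators of exponential automorphisms.

\begin{cor}
If $P\in\cA_n$ is locally nilpotent, then $P+P^*$ is essentially self-adjoint on $\cS(\C^n)$, and its unitary group preserves $\cS(\C^n)$.
\end{cor}
\begin{proof}
The element $\tau P\in\cA_{n+1}$ is locally nilpotent, and $\exp\ad(\tau P)$ maps $\partial_\tau$ to $C=\partial_\tau-P$. Let $U$ implement this automorphism. The operator $\Pi=\partial_\tau+\partial_\tau^*$ generates translations of ${\rm Im}\,\tau$, and $U\Pi U^*=\Pi-(P+P^*)$ is essentially self-adjoint on $\cS(\C^{n+1})$. These translations preserve $\cS(\C^{n+1})$ and commute with $U\Pi U^*$. Hence $e^{it\Pi}Ue^{-it\Pi}U^*$ is a unitary group that preserves $\cS(\C^{n+1})$, with generator $1\otimes(P+P^*)$ on this space. A dense invariant subspace of the domain of a generator is a core. A deficiency vector $v$ of $P+P^*$ would give a deficiency vector $u\otimes v$ of $1\otimes(P+P^*)$, so there is none. The group is therefore $1\otimes e^{it(P+P^*)}$, which gives the second assertion.
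\end{proof}

\subsection{Commuting positive factors}

By Theorem~\ref{th:Main}, for every automorphism $\phi$ the commutative algebra generated by the $\phi(w_j)$ and their adjoints is unitarily equivalent to an algebra of multiplication operators. Products of its positive elements are therefore positive. The following example shows that commutativity alone does not imply this.

\medskip
\noindent{\it Proof of Theorem~\ref{th:Product}:}
In $\cW_1$, consider the hermitian element
\[
 H=-i\Bigl((1+x^2)\frac{\rm d}{{\rm d}x}+x\Bigr)\,,\qquad [H,x]=-i(1+x^2)\,.
\]
Put $k_\pm=H\pm\frac32-ix$. The elements
\[
 a_\pm=k_\pm^*k_\pm=\Bigl(H\pm\frac32\Bigr)^2+x^2-i[H,x]=\Bigl(H\pm\frac32\Bigr)^2-1
\]
are polynomials in $H$. They commute, and
\[
 a_+a_-=H^4-\frac{13}{2}H^2+\frac{25}{16}\,.
\]

The substitution $v(\theta)=u(\tan\theta)/\cos\theta$ is unitary from $L^2(\R)$ to $L^2(I)$, where $I=(-\pi/2,\pi/2)$. It maps $C_c^\infty(\R)$ onto $C_c^\infty(I)$ and turns $H$ into $-i\,{\rm d}/{\rm d}\theta$. For $u\in C_c^\infty(\R)$ we thus have
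\begin{equation}\label{Form}
 \langle u,a_+a_-u\rangle=\int_I\Bigl(|v''|^2-\frac{13}{2}|v'|^2+\frac{25}{16}|v|^2\Bigr)\,{\rm d}\theta\,.
\end{equation}
For $v=\cos^2\theta$, the right-hand side equals
\[
 2\pi-\frac{13}{2}\cdot\frac{\pi}{2}+\frac{25}{16}\cdot\frac{3\pi}{8}=-\frac{85\pi}{128}\,.
\]
This $v$ and its first derivative vanish at both ends of $I$, so $v$ is a limit of functions in $C_c^\infty(I)$ in the Sobolev norm of order two. Hence (\ref{Form}) is negative for some $u\in C_c^\infty(\R)$. Tensoring $u$ with a Schwartz function of the remaining variables proves the first assertion for all $d$.

For $d\geq2$, let $a_\pm$ act in the variable $x_1$ and set $b_\pm=1+x_2^2a_\pm\geq1$. These elements commute, and
\[
 b_+b_-=1+x_2^2(a_++a_-)+x_2^4\,a_+a_-\,.
\]
Take the same $u$ and any non-zero Schwartz function $g$. The vectors $u(x_1)\,g(x_2-\rho,x_3,\ldots,x_d)$ have constant norm. The expectation value of $b_+b_-$ in them is a polynomial of degree four in $\rho$ with negative leading coefficient, so it tends to $-\infty$.\hfill$\Box$

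\begin{rem}
The minimal non-commutative preordering of \cite{SS} contains the hermitian squares and is closed under products of commuting elements. It therefore contains $a_+a_-$ and $b_+b_-$. Membership in it does not certify positivity in the Schr\"odinger representation, and for $d\geq2$ it does not even certify a lower bound.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Nelson} E.~Nelson, Analytic vectors, Ann.\ of Math.\ 70 (1959) 572--615.

\bibitem{Fuglede} B.~Fuglede, On the relation $PQ-QP=-iI$, Math.\ Scand.\ 20 (1967) 79--88.

\bibitem{Weil} A.~Weil, Sur certains groupes d'op\'erateurs unitaires, Acta Math.\ 111 (1964) 143--211.

\bibitem{Dixmier} J.~Dixmier, Sur les alg\`ebres de Weyl, Bull.\ Soc.\ Math.\ France 96 (1968) 209--242.

\bibitem{BKK} A.~Belov-Kanel and M.~Kontsevich, Automorphisms of the Weyl algebra, Lett.\ Math.\ Phys.\ 74 (2005) 181--199.

\bibitem{Kontsevich} M.~Kontsevich, Holonomic $\cD$-modules and positive characteristic, Japan.\ J.\ Math.\ 4 (2009) 1--25.

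\bibitem{KF} A.~Kanel-Belov and T.~Fedorov, The generalized Dixmier conjecture and the two-dimensional Jacobian conjecture, arXiv:2610.33919.

\bibitem{SS} Y.~Savchuk and K.~Schm\"udgen, Positivstellens\"atze for algebras of matrices, arXiv:1004.1529.

\bibitem{EFK} P.~Etingof, E.~Frenkel and D.~Kazhdan, An analytic version of the Langlands correspondence for complex curves, arXiv:1908.09677.

\bibitem{Shubin} M.~A.~Shubin, {\em Pseudodifferential Operators and Spectral Theory}, 2nd ed., Springer, 2001.

\bibitem{Kashiwara} M.~Kashiwara, Regular holonomic $\cD$-modules and distributions on complex manifolds, Adv.\ Stud.\ Pure Math.\ 8 (1987) 199--206.

\bibitem{Mochizuki} T.~Mochizuki, The Stokes structure of a good meromorphic flat bundle, J.\ Inst.\ Math.\ Jussieu 10 (2011) 675--712.

\bibitem{Sabbah} C.~Sabbah, {\em Introduction to Stokes Structures}, Lecture Notes in Math.\ 2060, Springer, 2013.

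\bibitem{Kedlaya} K.~S.~Kedlaya, Good formal structures for flat meromorphic connections, II: excellent schemes, J.\ Amer.\ Math.\ Soc.\ 24 (2011) 183--229.

\bibitem{Malgrange} B.~Malgrange, On irregular holonomic $\cD$-modules, S\'emin.\ Congr.\ 8, Soc.\ Math.\ France, 2004, 391--410.

\bibitem{BT} M.~Bojowald and A.~Tsobanjan, Quantization of dynamical symplectic reduction, Commun.\ Math.\ Phys.\ 382 (2021) 547--583.

\bibitem{Hormander} L.~H\"ormander, Quadratic hyperbolic operators, in {\em Microlocal Analysis and Applications}, Lecture Notes in Math.\ 1495, Springer, 1991, 118--160.

\end{thebibliography}

\end{document}
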